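\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\sT}{\mathsf T}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sM}{\mathsf M}
\newcommand{\Kh}{K^{\mathrm{hi}}}
\newcommand{\Kl}{K^{\mathrm{loc}}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\what}{\widehat}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

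\begin{document}

\title[Modified scattering with an internal mode]{Sharp decay and modified scattering for solitary waves with an internal mode}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B35, 35B40, 37K15}
\keywords{Nonlinear Schr\"odinger equation, asymptotic stability, internal mode, Fermi golden rule, modified scattering}

\begin{abstract}
We prove asymptotic stability on the whole line for solitary waves with an internal mode, in one dimensional Schr\"odinger equations whose nonlinearity is cubic at small amplitude. The wave may be large and the equation need not be integrable. We assume the usual spectral conditions, the Fermi golden rule, and a condition on two constants attached to the wave, which for a defocusing cubic term is a single inequality. Small perturbations in $H^1\cap L^2(x^2dx)$ that excite the mode then decay at the sharp rate $t^{-1/2}$, and the radiation has modified scattering. Its asymptotic profile has size one, however small the perturbation. The proof follows the radiation through its Zakharov--Shabat scattering data.
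\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The equation}
We study perturbations of solitary waves of
\begin{equation}\tag{NLS}\label{NLS}
i\partial_tu+\partial_x^2u-Vu+f(|u|^2)u=0,\qquad (t,x)\in\R_+\times\R .
\end{equation}
The function $f$ is smooth and real, with $f(0)=0$ and $f'(0)\neq0$. We rescale $u$ so that
\[
f'(0)=2\sigma,\qquad \sigma=\pm1 .
\]
The potential is smooth and real, and decays exponentially with its derivatives. If $V$ is even, all hypotheses and conclusions may be read on even functions. The case $V=0$ is included in this way.

Write $\jb{p,q}=\Re\int p\bar q$ and $\Sigma=H^1\cap L^2(x^2dx)$. Let $e^{i\omega t}Q_\omega(x)$ be a smooth family of solutions, with $Q_\omega\in H^1$ real and $\omega$ near $\omega_0>0$. The linearized equation is $ip_t=\cL p$, where
\[
\cL=-\partial_x^2+\omega+\cV,\qquad \cV p=\big(V-f(Q^2)\big)p-f'(Q^2)Q^2(p+\bar p).
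\]
Let $\mathcal H$ be the corresponding matrix operator, $\mathcal H(p,\bar p)=(\cL p,-\overline{\cL p})$. We make three standard assumptions, for $\omega$ near $\omega_0$.
\begin{itemize}
\item[(H1)] The mass $\mathfrak m(\omega)=\|Q_\omega\|_2^2$ has nonzero derivative, and $\jb{\cL p,p}\gtrsim\|p\|_{H^1}^2$ when $\jb{p,Q}=\jb{p,i\partial_\omega Q}=0$.
\item[(H2)] The only eigenvalues of $\mathcal H$ are $0$, of algebraic multiplicity two, and simple eigenvalues $\pm\lambda$ with $\lambda<\omega<2\lambda$. The equations $\mathcal H\Psi=\pm\omega\Psi$ have no nonzero bounded solution.
\item[(H3)] The Fermi golden rule holds: $(y_+,y_-)\neq0$.
\end{itemize}
The \emph{internal mode} is $\Xi z=z\phi_++\bar z\phi_-$. Here $\phi_\pm$ are real, $\int(\phi_+^2-\phi_-^2)=1$, and $\Xi(e^{-i\lambda t}z)$ solves the linearized equation. At second order the mode emits waves $y_\pm z^2e^{ik_\omega|x|}$ towards $\pm\infty$, where $k_\omega^2=2\lambda-\omega$. As the mode decays, their frequency differs from its final value by $\Lambda|z|^2$. The constants $y_\pm$ and $\Lambda$ are defined in Section \ref{secmod} by solving linear equations. Set
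\begin{equation}\label{consts}
\Gamma=4k_\omega(|y_+|^2+|y_-|^2),\qquad \alpha_\pm=\frac{2k_\omega|y_\pm|}{\Gamma},\qquad \kappa=\frac\Lambda\Gamma .
\end{equation}
For $\xi\in\R$ consider the system
\begin{equation}\label{model}
\frac{dp}{ds}=\frac\alpha s\mat0{s^{-i\kappa}e^{-i\xi s}}{-\sigma s^{i\kappa}e^{i\xi s}}0p,\qquad p(1,\xi)=\binom01 .
\end{equation}
Call $(\alpha,\kappa)$ \emph{admissible} if $|p_2(s,\xi)|$ is bounded above and away from zero for $s\geq1$ and $\xi\in\R$, uniformly for parameters near $(\alpha,\kappa)$. Our last assumption is new.
\begin{itemize}
\item[(H4)] The pairs $(\alpha_\pm,\kappa)$ are admissible at $\omega_0$.
\end{itemize}
We show in Appendix \ref{app} that, for an absolute constant $c_0>0$,
\begin{equation}\label{crit}
\begin{array}{ll}
\sigma=-1:&\text{(H4) holds if and only if } |\kappa|>2\max\alpha_\pm;\\[2pt]
\sigma=+1:&\text{(H4) holds if } \max\alpha_\pm<c_0\min(|\kappa|,|\kappa|^{1/2}).
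\end{array}
\end{equation}

\subsection{Previous results}
Germain, Pusateri and Rousset \cite{GPR} proved $t^{-1/2}$ decay and modified scattering for small solutions of the cubic equation with a generic potential without bound states; see also Naumkin \cite{Na}. Chen \cite{Ch} allowed one bound state. Collot and Germain \cite{CG} treated solitary waves of translation invariant equations, and Li and L\"uhrmann \cite{LL} treated the cubic soliton, which has threshold resonances. None of these works allows an internal mode.

Radiation damping of internal modes was studied by Buslaev and Perelman \cite{BP} and by Soffer and Weinstein \cite{SW}. On the line, Buslaev and Sulem \cite{BS} obtained global asymptotics for nonlinearities that vanish to order nine. For cubic nonlinearities, virial estimates give convergence on compact sets, without rates. This was done by Kowalczyk, Martel and Mu\~noz \cite{KMM} for odd perturbations of the $\phi^4$ kink, by Cuccagna and Maeda \cite{CM} for potentials with several bound states, and by Martel \cite{Ma} for the cubic-quintic equation. See \cite{CLY} for moving kinks.

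Much less is known about decay on the whole line at low powers. Delort and Masmoudi \cite{DM} control odd perturbations of size $\delta$ of the $\phi^4$ kink up to times $\delta^{-4+}$. Very recently Chen, Diebou, Kairzhan and Pusateri \cite{CDKP} obtained a result for all times, with the rate $t^{-1/2}\log t$, for a Klein--Gordon equation whose non-localized nonlinearity is quartic. They explain that this power is essentially the limit of their method.

\subsection{Motivation}
The equation in \cite{GPR} was proposed as a model for the stability of solitons when the nonlinearity is critical for dispersion. An internal mode changes the nature of that problem. A mode of size $\delta$ emits a wave of amplitude $\delta^2$ during a time $\delta^{-2}$. The Fourier transform of this wave has size one, and it is singular at the emitted frequency; compare \cite{LP,CDKP}. This size is invariant under the scaling of the cubic equation. Thus an arbitrarily small perturbation produces a \emph{large data} long range problem, with singular data. Our purpose is to solve it for \eqref{NLS}.

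\subsection{Main result}
\begin{thm}\label{main}
Assume \emph{(H1)--(H4)}, and let $M\geq1$. There are $\delta_0,\gamma_0>0$ with the following property. Let $u(0)=Q_{\omega_0}+p_0$, where
\begin{equation}\label{data}
\delta:=\Big|\int(\phi_+p_0-\phi_-\bar p_0)\,dx\Big|\in(0,\delta_0),\qquad \|p_0\|_\Sigma\leq M\delta .
\end{equation}
Then the solution is global and has the form
\[
u(t)=e^{i\theta(t)}\big(Q_{\omega(t)}+\Xi_{\omega(t)}z(t)\big)+\eta(t),\qquad \omega(t)\to\omega_*=\omega_0+O(\delta).
\]
Let $k_*=k_{\omega_*}$, and evaluate the constants \eqref{consts} at $\omega_*$.
\begin{itemize}
\item \emph{(Global decay).} For all $t\geq0$,
\begin{equation}\label{decay}
\big\|u(t)-e^{i\theta(t)}Q_{\omega_*}\big\|_{L^\infty(\R)}\lesssim\delta(1+\delta^2t)^{-1/2}.
\end{equation}
\item \emph{(Radiation damping).} For some $t_0\approx\delta^{-2}$,
\begin{equation}\label{damp}
\Gamma(t+t_0)|z(t)|^2=1+O\big(\delta^{1/2}(1+\delta^2t)^{-\gamma_0}\big).
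\end{equation}
\item \emph{(Modified scattering).} There is $W\in L^2\cap L^\infty$, continuous off $\pm k_*$, such that for $t\geq1$
\begin{equation}\label{asym}
\eta(t,x)=\frac{e^{ix^2/4t}}{\sqrt t}\exp\Big(2i\sigma\Big|W\Big(\frac x{2t}\Big)\Big|^2\log t\Big)W\Big(\frac x{2t}\Big)+\mathrm{Err}(t,x).
\end{equation}
The error tends to zero in $L^2(\R)$. It is $O(t^{-1/2-\gamma_0})$ uniformly where $\big||x|/2t-k_*\big|\geq t^{-1/4}$.
\item \emph{(The profile near the resonance).} Let $p$ solve \eqref{model} with parameters $(\alpha_\pm,\kappa)$. For $0<|k\mp k_*|\leq k_*/2$,
\begin{equation}\label{prof}
2\pi|W(k)|^2=\Big|\log\big|p_2\big(\infty,t_0(k_*^2-k^2)\big)\big|\Big|+O(\delta^{1/2}).
\end{equation}
In particular $\|W\|_\infty\approx1$ uniformly in $\delta$.
\end{itemize}
\end{thm}

For small ground states the hypotheses reduce to conditions on $V$.

\begin{cor}\label{cor}
Suppose that $-\partial_x^2+V$ has no zero resonance and exactly two eigenvalues $E_0<E_1$, with real normalized eigenfunctions $\varphi_0,\varphi_1$. Suppose that $2E_1-E_0=k^2$ with $k>0$, that $\int\varphi_0\varphi_1^2\psi\neq0$ for some solution of $-\psi''+V\psi=k^2\psi$, and that
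\[
c(V):=\int(\varphi_0^4-8\varphi_0^2\varphi_1^2+4\varphi_1^4)\,dx\neq0 .
\]
If $\sigma=-1$, or if $\sigma=1$ and $k<c_0^2|c(V)|$, then Theorem \ref{main} applies to every sufficiently small ground state. There are potentials that satisfy these conditions for each sign.
\end{cor}

We add some comments.
\begin{enumerate}
\item \emph{Sharpness.} By \eqref{asym} and \eqref{prof}, $\liminf t^{1/2}\|\eta(t)\|_\infty\gtrsim1$. So the rate is optimal, and the bound $\delta t^{-1/2}$ that holds in \cite{GPR,Ch} is false here.
\item \emph{Integrability.} Nothing is assumed about the higher order terms of $f$. We use only the Lax pair of the leading term at zero amplitude.
\item \emph{The data.} Condition \eqref{data} is open. It holds for all small multiples of any function with a nonzero component on the mode. Conditions of this type also appear in \cite{BS,CDKP}.
\item \emph{What is not proved.} We do not describe the dynamics when (H4) fails. When $V=0$ we treat even perturbations only, and we do not verify (H1)--(H4) for a particular $f$.
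\end{enumerate}

\subsection{Ideas of the proof}
\subsubsection{The equation on the scattering data}
We cut the radiation off to a half-line and take its Zakharov--Shabat scattering data. The cubic term then disappears, and the data solve a linear system driven by the other terms. This formula goes back to Kaup \cite{Ka}. Deift and Zhou \cite{DZ1} used it for small perturbations of the defocusing cubic equation, with reflection coefficients in $H^1$. Our reflection coefficient is in general discontinuous in the limit. Near the emitted frequency the system reduces to \eqref{model}.

\subsubsection{Decay from rough scattering data}
We compare the Jost solutions with the parabolic cylinder model of \cite{Its,DZ2} through an exact identity. Sharp decay then follows from two facts: a bound on the Jost solutions, and bounded $\mathsf p$-variation of the data, for some $\mathsf p<2$, on dyadic intervals around the singularity. The first is immediate if $\sigma=1$. If $\sigma=-1$ we prove it by a sector argument in the manner of Helson and Szeg\H o \cite{HS}.

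\subsubsection{The bootstrap argument}
To follow the mode we need integrable local decay for the part of the radiation that is not forced by it. We measure this part in $L^2(\jb t^{1+2\gamma}dt)$. The matching space for the scattering data is $H^{1/2+\gamma}$ in the energy variable, which is an algebra. In these norms the quintic terms are perturbative without any null structure.

\subsubsection{Structure of the proof}
Section \ref{secspec} contains the spectral theory. Section \ref{secprel} gives the linear estimates and the dynamics of the mode. We estimate the scattering data in Section \ref{secw} and the radiation in Section \ref{secpt}. Section \ref{secend} closes the bootstrap. The appendix proves \eqref{crit} and Corollary \ref{cor}.

\section{Spectral theory}\label{secspec}

Fix $\beta>0$ so small that $V$, $Q$, $\phi_\pm$ and the decaying parts of the functions $Y_j$ below are $O(e^{-10\beta|x|})$, with their derivatives. The norms for solutions and for sources are
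\[
\|p\|_-=\|e^{-\beta\jb x}p\|_{H^1},\qquad \|F\|_+=\|e^{3\beta\jb x}F\|_{L^2}.
\]
We write $O_\pm$ for bounds in these norms, and $\what F(k)=\int e^{iky}F(y)\,dy$.

\subsection{A reference operator and the linearization}
Let $H_0=-\partial_x^2+V_0$, where $V_0\geq0$ is smooth, even, nonzero and supported in $[-1,1]$. It has no eigenvalue and no zero resonance. Let $\psi(x,k)$ solve $H_0\psi=k^2\psi$, with $\psi$ a multiple of $e^{-ikx}$ for $x\leq-1$, and $\psi-e^{-ikx}$ a multiple of $e^{ikx}$ for $x\geq1$. The following facts are classical \cite{DT}. The function $\psi$ is analytic for $\Im k>0$, and $\psi(x,0)=0$. For real $k$ we have $|\partial_k^j\psi|+\jb k^{-1}|\partial_x\partial_k^j\psi|\lesssim\jb x^j$. For $\Im k=\beta$,
\begin{equation}\label{psib}
\jb k\,|\psi-e^{-ikx}|+|\partial_x(\psi-e^{-ikx})|\lesssim1 .
\end{equation}
If $F$ is supported in $[1,\infty)$, then
\begin{equation}\label{rep}
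e^{-itH_0}F=\frac1{2\pi}\int\psi(x,k)e^{-ik^2t}\what F(k)\,dk .
\end{equation}

Let $\mathcal Z$ be the real span of $iQ,\partial_\omega Q,\Xi1,\Xi i$. Let $\Pi$ be the projection along $\mathcal Z$ onto $(i\mathcal Z)^\perp$. We use the limiting absorption principle in the following form; see also \cite{BP,KS}.
\begin{itemize}
\item[(R)] The operators $(H_0-\tau)^{-1}$ and $(\mathcal H-\tau)^{-1}\Pi$ are bounded from $\|\cdot\|_+$ to $\|\cdot\|_-$, uniformly in $\Im\tau\geq0$. Their boundary values are uniformly Lipschitz in $\tau$ away from the thresholds $\tau_0$, and Lipschitz in $\sqrt{\tau-\tau_0}$ near them.
\end{itemize}
For $H_0$ this is read from the kernel. For $\mathcal H$, compare with $\mathrm{diag}(H_0+\omega,-H_0-\omega)$, using a Neumann series for large $\tau$ and the Fredholm alternative otherwise. An obstruction on the continuous spectrum is an outgoing solution. Such a solution has zero flux, so it is an eigenfunction or a threshold resonance, and (H2) excludes both.

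\subsection{Modulation and the constants $\Gamma$, $\Lambda$}\label{secmod}
By (H1) and the conservation laws \cite{We}, the solution is global and
\begin{equation}\label{orb}
u=e^{i\theta}(Q_\omega+\Xi_\omega z+v),\qquad v=\Pi_\omega v,\qquad |\omega-\omega_0|+|z|+\|v\|_{H^1}\lesssim\delta .
\end{equation}
Also $|z(0)|=\delta+O(\delta^2)$ and $\|v(0)\|_\Sigma\lesssim\delta$. Let $N(p)$ be the part of $f(|Q+p|^2)(Q+p)$ of order at least two in $p$, and let $N_2$ be its quadratic part. With $\mu=\theta'-\omega$,
\begin{equation}\label{veq}
iv_t=\cL v+\mu(Q+\Xi z+v)-i\omega'\partial_\omega(Q+\Xi z)-i\Xi(z'+i\lambda z)-N(\Xi z+v).
\end{equation}

Let $G[z]=z^2G_1+|z|^2G_2+\bar z^2G_3$ be the element of $N_2(\Xi z)+i\mathcal Z$ that is orthogonal to $\mathcal Z$. The $G_j$ are real. Put $(\tau_1,\tau_2,\tau_3)=(k_\omega^2,-\omega,-2\lambda-\omega)$. Applying (R) at $2\lambda+i0$ and at $0$, we find $Y[z]=z^2Y_1+|z|^2Y_2+\bar z^2Y_3$ in the range of $\Pi$ such that
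\begin{equation}\label{Yeq}
z^2(\partial_x^2+\tau_1)Y_1+|z|^2(\partial_x^2+\tau_2)Y_2+\bar z^2(\partial_x^2+\tau_3)Y_3=\cV Y[z]-G[z].
\end{equation}
The functions $Y_2$, $Y_3$ and $Y_1-y_\pm e^{ik_\omega|x|}$ decay exponentially as $x\to\pm\infty$. This defines $y_\pm$. The $Y_j$ are smooth in $\omega$ for the norm $\|\cdot\|_-$. Multiply the $z^2$ equation by $\bar Y_1$ and the conjugate of the $\bar z^2$ equation by $Y_3$. Adding, integrating and taking imaginary parts gives
\begin{equation}\label{flux}
\Im\int(G_1Y_1+G_3\bar Y_3)=\Im\int Y_1''\bar Y_1=k_\omega(|y_+|^2+|y_-|^2)=\Gamma/4 .
\end{equation}

Set $g=v-Y[z]$ and $\eta=e^{i\theta}v$. We write $\mathrm{osc}_n$ for a combination of monomials $z^j\bar z^{n-j}$, $2j\neq n$, with coefficients smooth in $\omega$.

\begin{lem}\label{nf}
Let $e_0=\|g\|_-+|z|^3$. Then $|\mu|+|\omega'|+|z'+i\lambda z|\lesssim|z|^2+e_0^2$. There are smooth real $\lambda_1(\omega)$, $\mu_1(\omega)$ and a variable $\tilde z=z+O(|z|^2)$ such that
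\begin{align}
\tilde z'&=-i(\lambda+\lambda_1|\tilde z|^2)\tilde z-\tfrac12\Gamma|\tilde z|^2\tilde z+O(|z|e_0+e_0^2),\label{zeq}\\
\mu&=\mu_1|z|^2+\mathrm{osc}_2+O(e_0),\label{mueq}\\
(\|v\|_2^2)'&=\tfrac12\Gamma|z|^4+\mathrm{osc}_4+O(|z|^2e_0+e_0^2).\label{meq}
\end{align}
Moreover
\begin{equation}\label{etaeq}
i\eta_t+\eta_{xx}+f(|\eta|^2)\eta=F^\eta,\qquad F^\eta=e^{i\theta}(\cV v-G[z])+O_+(|z|^3+\delta e_0).
\end{equation}
\end{lem}

\begin{proof}
Pair \eqref{veq} with the basis of $\mathcal Z$. This gives an invertible linear system for $(\mu,\omega',z'+i\lambda z)$. Its solution consists of terms quadratic and cubic in $z$, a term bilinear in $(z,v)$, and a remainder $O(|z|^4+\|v\|_-^2)$. The quadratic terms turn $N_2(\Xi z)$ into $G[z]$ in \eqref{veq}. Since $N(\Xi z+v)-f(|v|^2)v$ is exponentially localized, we get the first claim, \eqref{mueq} and \eqref{etaeq}. The identity $(\|\eta\|_2^2)'=2\Im\int F^\eta\bar\eta$, with \eqref{Yeq} and \eqref{flux}, gives \eqref{meq}.

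In the equation for $z$, insert $v=Y[z]+g$. Remove all quadratic and cubic monomials except $|z|^2z$ by a polynomial change of variable. The $\omega$-dependence of this change only affects the remainder. By time reversal, the terms that do not involve $v$ have imaginary coefficients. So the quadratic part of the change is real, and these terms contribute to $\lambda_1$ only. As $N_2$ is a gradient, the bilinear term contributes to $(|z|^2)'$ the quantity
\[
-2\jb{DN_2(\Xi z)v,\Xi(iz)}=-2\jb{v,DN_2(\Xi z)\Xi(iz)}=-4\jb{v,i(z^2G_1-\bar z^2G_3)} .
\]
For $v=Y[z]$ its mean over $\arg z$ is $-\Gamma|z|^4$, by \eqref{flux}. This proves \eqref{zeq}.
\end{proof}

We can now define
\begin{equation}\label{Lam}
\Lambda=2\lambda_1-\mu_1-\mathfrak n\,\frac{\partial_\omega(k_\omega^2)}{\mathfrak m'(\omega)},\qquad \mathfrak n=\int(\phi_+^2+\phi_-^2)-\frac12 .
\end{equation}
From \eqref{orb} and \eqref{etaeq} we also get $\partial_t\|x\eta\|_2\lesssim\delta$, so that
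\begin{equation}\label{mom}
\|\jb x\eta(t)\|_2\lesssim\delta\jb t,\qquad \|\eta(t)\|_1\lesssim\delta\jb t^{1/2}.
\end{equation}

\subsection{Jost solutions of the Zakharov--Shabat system}
Let $\chi$ be smooth, with $\chi=0$ for $x\leq1$ and $\chi=1$ for $x\geq2$. Put $w=\chi\eta$. Everything said about $w$ also applies to $\chi(x)\eta(t,-x)$, with $y_-$ in place of $y_+$. We have
\begin{equation}\label{weq}
iw_t+w_{xx}+f(|w|^2)w=F:=\chi F^\eta+2\chi'\eta_x+\chi''\eta+f(|w|^2)w-\chi f(|\eta|^2)\eta .
\end{equation}
Let $\mathsf e=\mathrm{diag}(1,0)$ and
\[
\sQ=\mat0w{-\sigma\bar w}0,\qquad \mathsf A=-ik\mathsf e+\sQ .
\]
Let $\sT(x,k)$ solve $\sT_x=\mathsf A\sT$ with $\sT(0)=I$. For $\Im k\geq0$ define the Jost solutions by
\[
m^+_x=\mathsf Am^+,\quad m^+(+\infty)=\tbinom01,\qquad m^-_x=(\mathsf A+ik)m^-,\quad m^-(0)=\tbinom10 .
\]
They are analytic in $k$ and bounded by $\exp\|w\|_1$. The scattering data $a,b$ are defined by $m^+(t,0,k)=(e^{-ik^2t}b,a)^T$. Then $\det(m^-,m^+)=a$. Put $\wt m(k)=(\overline{m_2(\bar k)},-\sigma\overline{m_1(\bar k)})^T$ and $\Theta=kx+k^2t$. For real $k$ we have $|a|^2+\sigma|b|^2=1$ and
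\begin{equation}\label{rel}
\frac{m^-}a=\wt m^++\sigma\frac{\bar b}ae^{i\Theta}m^+,\qquad \frac{m^+}a=-\sigma\wt m^-+\frac bae^{-i\Theta}m^- .
\end{equation}
Indeed both sides solve the same equation and agree at $x=0$. The ratio $\rho=m_1^+/m_2^+$ satisfies
\begin{equation}\label{ric}
\rho_x=-ik\rho+w+\sigma\bar w\rho^2,\qquad\text{hence}\quad |\rho|\leq\frac{2\|w\|_\infty}{\Im k}\quad\text{if }\Im k\geq4\|w\|_\infty .
\end{equation}
The same bound holds for $m_2^-/m_1^-$.

We recall two known facts. First, $\|b\|_\Sigma+\|a-1\|_{H^1}\lesssim\|w\|_\Sigma$ when the right side is small \cite{Zh}. Second, if $a$ has no zeros in $\Im k\geq0$, the trace identities \cite{FT} read
\begin{equation}\label{trace}
\int\big|\log|a|\big|\,dk=\pi\|w\|_2^2,\qquad \int k^2\big|\log|a|\big|\,dk=\pi\int(|w_x|^2-\sigma|w|^4).
\end{equation}

\begin{lem}\label{evol}
For real $k$, the vector $m=m^+(t,0,k)$ solves $m_t=(-ik^2\mathsf e+\Kl+\Kh)m$, where
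\[
\Kl=i\int_0^\infty\sT^{-1}\mat0F{\sigma\bar F}0\sT\,dy,\qquad \Kh=i\int_0^\infty \mathfrak f\,\sT^{-1}[\mathsf e,\sQ]\,\sT\,dy,
\]
and $\mathfrak f=2\sigma|w|^2-f(|w|^2)=O(|w|^4)$. We have $\Kl_{21}=-\sigma\overline{\Kl_{12}}$, $\Kl_{22}=-\Kl_{11}$ and
\begin{equation}\label{Kloc}
\|\Kl_{12}-i\what F\|_\Sigma+\|\Kl_{11}\|_{H^1}\lesssim\|w\|_-\|F\|_+ .
\end{equation}
\end{lem}

\begin{proof}
The second Lax matrix is
\[
\mathsf B=\mat{-ik^2+i\sigma|w|^2}{kw+iw_x}{-\sigma(k\bar w-i\bar w_x)}{-i\sigma|w|^2}.
\]
A computation using \eqref{weq} gives
\[
\mathsf C:=\mathsf A_t-\mathsf B_x+[\mathsf A,\mathsf B]=-i\mat0{F+\mathfrak fw}{\sigma(\bar F+\mathfrak f\bar w)}0 .
\]
Thus $(\partial_x-\mathsf A)(m_t^+-\mathsf Bm^+)=\mathsf Cm^+$. Integration from $+\infty$ to $0$ gives the equation for $m$ when $u(0)$ is Schwartz. The general case follows by continuous dependence in $\Sigma$.

For \eqref{Kloc}, note that
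\[
\Kl_{12}=i\int e^{iky}(F\sT_{22}^2-\sigma\bar F\sT_{12}^2)\,dy,\qquad \Kl_{11}=i\int e^{iky}(F\sT_{22}\sT_{21}-\sigma\bar F\sT_{12}\sT_{11})\,dy .
\]
Let $|\Im k|\leq\jb y^{-1}$, and let $O(\cdot)$ include a factor $\jb y^Ce^{C\delta y}\|w\|_{H^1(0,y)}$. One integration by parts in the Volterra equations shows that $\sT_{12}$, $\sT_{21}$ and $\sT_{22}-1$ are $O(\jb k^{-1})$. Insert $ik\sT_{12}=w\sT_{22}-\partial_y\sT_{12}$ in $\partial_y\sT_{22}=-\sigma\bar w\sT_{12}$ and integrate by parts again. This gives $ik(\sT_{22}-1)=-\sigma\int_0^y|w|^2+O(\jb k^{-1})$. Plancherel's theorem now bounds $\jb k(\Kl_{12}-i\what F)$ in $L^2$. Cauchy's estimate bounds the $k$-derivatives.
\end{proof}

\section{Preliminary results}\label{secprel}

In Lemma \ref{jost} we find a number $\vartheta\in(\frac12,1)$ that depends only on the bounds for $|p_2|$ in (H4). We fix
\[
\gamma=\frac{1-\vartheta}{10},\qquad \gamma_1=\frac\gamma{10},\qquad \ell(t)=\frac{\delta^2}{1+\delta^2t}.
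\]
For a function on $[0,T]$ let $\|e\|_\Y=\|\jb t^{1/2+\gamma}e\|_{L^2}$. We write $\Y_\pm$ for this norm applied to $\|\cdot\|_\pm$. Note that $\int_t^T|e|\lesssim\jb t^{-\gamma}\|e\|_\Y$ and $\|\ell^{3/2}\|_\Y\lesssim\delta^{1-2\gamma}\leq\delta^{9/10}$. Constants never depend on $T$ or $\delta$.

\subsection{The algebra for the scattering data}
For a function $\Phi(k)$, use the variable $\tau=k|k|$ and set
\[
\|\Phi\|_\B=\|\Phi\|_\infty+\Big(\iint\frac{|\Phi(k)-\Phi(k')|^2}{|\tau-\tau'|^{2+2\gamma}}d\tau d\tau'\Big)^{1/2},\qquad
\|\Phi\|_{\A,t}=\|\Phi\|_\B+\jb t^{1/2+\gamma}\|\Phi\|_{L^2(d\tau)} .
\]
Write $\|\cdot\|_\A=\|\cdot\|_{\A,0}$. Then $\B$ is a Banach algebra, and $\A=H^{1/2+\gamma}(d\tau)$ is an ideal in it.

\begin{lem}\label{alg}
\begin{itemize}
\item[(i)] $\|\Phi\|_\B\lesssim\|\Phi\|_{H^{1/2+2\gamma}(dk)}$. In particular $\Sigma\subset\A$.
\item[(ii)] Bounded Lipschitz functions of $k$ multiply $\A$, and $\|e^{\pm ik^2t}\Phi\|_\A\lesssim\|\Phi\|_{\A,t}$.
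\item[(iii)] $\big\|\int_0^Te^{ik^2t}\what F(t,k)\,dt\big\|_\A\lesssim\|F\|_{\Y_+}$.
\item[(iv)] $\big\|\int\psi(x,k)e^{-ik^2t}\Phi(k)\,dk\big\|_{\Y_-}\lesssim\|\Phi\|_\A$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) follows from $|\tau-\tau'|\approx|k-k'|(|k|+|k'|)$. For (ii), the integral
\[
\int|h(k)-h(k')|^2|\tau-\tau'|^{-2-2\gamma}d\tau'
\]
is $O(1+|\tau|^{-2\gamma})$ if $h$ is bounded and Lipschitz, and $O(t^{1+2\gamma})$ if $h=e^{\pm ik^2t}$. For (iii), apply Plancherel's theorem in $t$ for each $y$, multiply by $e^{iky}$ using (ii), and integrate in $y$.

For (iv), let $\Psi(\tau)=\psi\Phi/k$. By (ii), $\Psi$ and $\partial_x\Psi$ have norm $O(\jb x^2\|\Phi\|_\A)$ in $\A$. The integral equals $\frac12\int_0^\infty e^{-it\tau}(\Psi(\tau)-\Psi(-\tau))\,d\tau$. The bracket vanishes at $0$, so its extension by zero is in $H^{1/2+\gamma}$. Plancherel's theorem concludes.
\end{proof}

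The next lemma transfers regularity from the primitive of a coefficient to a solution. Write $\mathsf D\Phi=\Phi(k)-\Phi(k')$.

\begin{lem}\label{gron}
Let $n_t=\cE(t,k)n$, where $|\cE|\leq\epsilon(t)$, $\int\epsilon\lesssim1$ and $|n(0)|\lesssim1$. Put $Z(t)=\int_0^t\cE$. Then
\[
|\mathsf Dn(t)|\lesssim|\mathsf Dn(0)|+|\mathsf DZ(t)|+\int_0^t\epsilon|\mathsf DZ|,\qquad
|n_1(t)|\lesssim|n_1(0)|+|Z_{12}(t)|+\int_0^t\epsilon|Z_{12}| .
\]
\end{lem}

\begin{proof}
Integrate $\int(\mathsf D\cE)n$ and $\int\cE_{12}n_2$ by parts, and apply Gronwall's inequality.
\end{proof}

\subsection{Linear estimates}
Let $\cG F(t)=-i\int_0^te^{-i(t-t')H_0}F(t')\,dt'$.

\begin{lem}\label{lin}
\begin{itemize}
\item[(i)] $\|e^{-itH_0}\eta_0\|_{\Y_-}\lesssim\|\eta_0\|_\Sigma$ and $\|\cG F\|_{\Y_-}\lesssim\|F\|_{\Y_+}$.
\item[(ii)] If $ip_t=\cL_{\omega_0}p+F$ and $p(0)=0$, then $\|\Pi_{\omega_0}p\|_{\Y_-}\lesssim\|F\|_{\Y_+}$.
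\item[(iii)] For fixed $\omega$ and a scalar function $\zeta(t)$,
\[
\big\|\cG[\zeta(\tau_j-H_0)Y_j]-\zeta Y_j\big\|_{\Y_-}\lesssim|\zeta(0)|+\|\zeta'+i\tau_j\zeta\|_\Y .
\]
\item[(iv)] If $\theta'=\omega_0+O(\delta)$, then $\big\|e^{-i\theta}\cG[e^{i\theta}F]-e^{-i\omega_0t}\cG[e^{i\omega_0t}F]\big\|_{\Y_-}\lesssim\delta^{1/2-\gamma}\|F\|_{\Y_+}$.
\end{itemize}
\end{lem}

\begin{proof}
Take the Laplace transform in time. By (R) and the computation in Lemma \ref{alg}(ii), the two resolvents multiply Hilbert valued $H^{1/2+\gamma}(d\tau)$. This proves (ii) and the bound for $\cG$.

Next we use the usual local decay estimates for $t>0$ (compare \cite{BS}):
\begin{equation}\label{locdec}
\|e^{-itH_0}F\|_-\lesssim t^{-3/2}\|F\|_+,\qquad \|e^{-itH_0}Y_j\|_-\lesssim\jb t^{-3/2}.
\end{equation}
To check them, note that \eqref{rep} holds for any localized $F$ if $e^{iky}$ is replaced by the corresponding Jost solution of $H_0$. For $t\geq1$ use stationary phase and $\psi(x,0)=0$. For $t\leq1$, the frequencies $\jb k\approx2^j$ contribute $2^{3j/2}\jb{2^jt}^{-2}\|F\|_+$. Finally $Y_j$ is $(\tau_j+i0-H_0)^{-1}$ applied to a smooth localized function. The poles of this factor can be avoided on the side where $e^{-ik^2t}$ decays.

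To finish (i), split $\eta_0$ into pieces supported in $x\geq1$, $x\leq-1$ and $|x|\leq2$. Use Lemma \ref{alg}(iv) for the first two, and \eqref{locdec} with the $H^1$ bound for the last.

Since $\Y\subset L^1$, convolution with a kernel $h$ on $\R_+$ has norm at most $C\|h\|_1+C\|h1_{t\geq1}\|_\Y$ on $\Y$. Part (iii) follows by integration by parts in time and \eqref{locdec}. For (iv), an idea found in \cite{Be}, take $h=\min(1,\delta t)t^{-3/2}$.
\end{proof}

\subsection{The bootstrap assumptions and the discrete modes}
Choose $C_0$ large in terms of $\Gamma(\omega_0)^{\pm1}$. We assume that on $[0,T]$, and for both half-lines,
\begin{equation}\label{boot}
C_0^{-1}\ell\leq|z|^2\leq C_0\ell,\qquad \|g\|_{\Y_-}\leq\delta^{3/4},\qquad \int_0^T\jb t^\gamma\|\Kh(t)\|_{\A,t}\,dt\leq\delta^{3/4}.
\end{equation}
These bounds will be improved in Propositions \ref{modes}, \ref{close} and \ref{high}, respectively. Put
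\[
e=\|g\|_-+\ell^{3/2},\qquad (\zeta_1,\zeta_2,\zeta_3)=e^{i\theta}(z^2,|z|^2,\bar z^2).
\]
Then $e\lesssim\delta$ by \eqref{orb}, and $\|e\|_\Y\lesssim\delta^{3/4}$.

\begin{prop}\label{modes}
The first bound in \eqref{boot} holds with $C_0/2$. There are $\omega_*$, $\theta_*$ and $t_0\approx\delta^{-2}$ such that $|\omega-\omega_*|\lesssim\ell^{1/2}$ and, with $s=1+t/t_0$,
\begin{equation}\label{zeta}
\zeta_1=\frac{e^{i\theta_*}}{\Gamma t_0}s^{-1-i\kappa}e^{-ik_*^2t}+O(\delta^{1/2}\ell s^{-\gamma}).
\end{equation}
Here and from now on, $Y_j$, $\tau_j$ and the constants \eqref{consts} are evaluated at $\omega_*$. Moreover
\begin{equation}\label{frozen}
\begin{gathered}
|\zeta_j'+i\tau_j\zeta_j|\lesssim\ell^{3/2}+\delta e,\qquad \eta=\sum_j\zeta_jY_j+e^{i\theta}g+O_-(\ell^{3/2}),\\
F^\eta=\sum_j\zeta_j(\partial_x^2+\tau_j)Y_j+e^{i\theta}\cV_{\omega_0}g+O_+(\ell^{3/2}+\delta e).
\end{gathered}
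\end{equation}
\end{prop}

\begin{proof}
Let $I=|\tilde z|^2$. By \eqref{zeq} and the bound on $\|e\|_\Y$,
\begin{equation}\label{Ieq}
\Big(\frac1I\Big)'=\Gamma(\omega)+O\Big(\frac e\ell+\frac{e^2}{\ell^{3/2}}\Big),\qquad
\ell(t)\int_0^t\Big(\frac e\ell+\frac{e^2}{\ell^{3/2}}\Big)\lesssim\delta^{1/2}(1+\delta^2t)^{-\gamma}.
\end{equation}
This proves the first claim.

One integration by parts bounds $\int_t^T\mathrm{osc}_4$ by $C\ell^2+C\int_t^T(\ell e+e^2)$. By \eqref{zeq} and \eqref{meq}, the change of $\|v\|_2^2+I/2$ between $t$ and $T$ has the same bound. The conserved mass is
\[
\|u\|_2^2=\mathfrak m(\omega)+\|\Xi z\|_2^2+2\jb{\Xi z,v}+\|v\|_2^2 .
\]
Define $\omega_*=\omega_0+O(\delta)$ by $\mathfrak m(\omega_*)=\|u\|_2^2-\|v(T)\|_2^2-I(T)/2$. Then
\begin{equation}\label{omega}
\mathfrak m(\omega)-\mathfrak m(\omega_*)=-\mathfrak nI+\mathrm{osc}_2+O\big(\ell^{1/2}(\ell+e)+\delta^{3/4}\jb t^{-1-\gamma}\big).
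\end{equation}
Together with \eqref{orb}, this gives $|\omega-\omega_*|\lesssim\ell^{1/2}$. Now \eqref{frozen} follows from Lemma \ref{nf} and \eqref{Yeq}.

Inserting \eqref{omega} in \eqref{Ieq}, we get $\Gamma t_0sI=1+O(\delta^{1/2}s^{-\gamma})$, where $t_0=(\Gamma I(0))^{-1}$. By \eqref{zeq}, \eqref{mueq}, \eqref{omega} and \eqref{Lam},
\[
(\theta+2\arg\tilde z)'=-k_*^2-\Lambda I+\mathrm{osc}_2+O\big(e+e^2\ell^{-1/2}+\delta^{3/4}\jb t^{-1-\gamma}\big).
\]
The integral of the last two terms over $[t,T]$ is $O(\delta^{1/2}s^{-\gamma})$. This proves \eqref{zeta}.
\end{proof}

\section{Weighted estimate}\label{secw}

As in \cite{GPR}, regularity in the spectral variable takes the place of a spatial weight. Let $\Delta(k)=\min(1,|k+k_*|)$, and define $\mathsf p<2$ by $1/\mathsf p=\frac12+\gamma_1$. The $\mathsf p$-variation of a function $R$ is the supremum of $(\sum|R(k_{j+1})-R(k_j)|^{\mathsf p})^{1/\mathsf p}$ over increasing sequences.

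\begin{prop}\label{reg}
Assume \eqref{boot}. Let $t\leq T$, and let $R$ be one of $b/a$, $\bar b/a$, $\log|a|$.
\begin{itemize}
\item[(i)] $|a|\approx1$ on $\Im k\geq0$, with constants that depend only on those in \emph{(H4)}.
\item[(ii)] $|R(k)-R(k')|\lesssim(|k-k'|/\Delta(k))^{\gamma_1}$ for real $k,k'$.
\item[(iii)] On an interval $J$ at distance $h$ from $-k_*$, the $\mathsf p$-variation of $R$ is $O(\log(2+|J|/h))$.
\item[(iv)] For real $k$ and $1\leq t\leq t'\leq T$, we have $|(b,a)(t')-(b,a)(t)|\lesssim t^{-\gamma_1}+(t\Delta(k))^{-1}$.
\end{itemize}
\end{prop}

The proof occupies this section. By \eqref{weq} and \eqref{frozen},
\[
F=\sum_j\zeta_jF_j+O_+(e),\qquad F_j=(\partial_x^2+\tau_j)(\chi Y_j).
\]
The $F_j$ are Schwartz functions. Since $Y_1$ is outgoing, integration by parts gives
\begin{equation}\label{F1}
\what F_1(k_*)=0,\qquad \what F_1(-k_*)=2ik_*y_+ .
\end{equation}

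\subsection{Away from the resonance}\label{secaway}
Here norms are taken over $\Omega=\{|k+k_*|\geq k_*/8\}$. Set
\[
P=\sum_j\zeta_j(t)\frac{\what F_j(k)}{\tau_j-k^2},\qquad r=\what F-(i\partial_t-k^2)P,\qquad X=\mat0{-P}{\sigma\bar P}0 .
\]
By \eqref{F1} the quotients are restrictions of Schwartz functions. So $r$ is the Fourier transform of a function $O_+(e)$, plus three fixed Schwartz functions with coefficients $O(e)$. Put $m=(I+X)\breve n$. Lemma \ref{evol} gives
\begin{equation}\label{E}
\breve n_t=(-ik^2\mathsf e+E)\breve n,\qquad E=i\mat0r{\sigma\bar r}0+\Kh+E' .
\end{equation}
The matrix $E'$ collects the terms estimated in \eqref{Kloc}, and products of $X$ with $r$, $\Kl$ or $\Kh$. Its off-diagonal entries in $\A$, and its diagonal entries in $\B$, are bounded by a constant times
\begin{equation}\label{e2}
e_2=(\ell+e)^2+\ell\|\Kh\|_\A,\qquad\text{where}\quad\int_0^T\jb t^{1/2+\gamma}e_2\,dt\lesssim\delta^{9/10}.
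\end{equation}

Let $n=(e^{ik^2t}\breve n_1,\breve n_2)$, and write its equation as $n_t=\cE n$. Then $\int\|\cE\|_\infty\lesssim\delta^{3/4}$. By Lemma \ref{alg}(ii)--(iii) and \eqref{boot}, the primitive of $\cE$ is $O(\delta^{3/4})$ in $\B$, and its off-diagonal entries are $O(\delta^{3/4})$ in $\A$. Lemma \ref{gron} and Minkowski's inequality give
\begin{equation}\label{nbound}
\|n_1(t)\|_\A+\|n_2(t)-1\|_\B\lesssim\delta^{3/4}.
\end{equation}
Since $\|P\|_{\A,t}\lesssim\delta^{9/10}$, the same bound holds for $b$ and $a-1$. Part (iv) on $\Omega$ follows from $\int_t^T\|\cE\|_\infty\lesssim\jb t^{-\gamma}$.

\subsection{Near the resonance}
On $\Omega'=\{|k+k_*|\leq k_*/2\}$ we repeat the reduction, but replace $\what F_1$ by $\what F_1-\what F_1(-k_*)$ in $P$. The new $P$ is smooth, and $r$ gains the term $2ik_*y_+\zeta_1$. By \eqref{zeta},
\[
n_t=(\mathcal K+\cE)n,\qquad \mathcal K_{12}=-\sigma\overline{\mathcal K_{21}}=e^{i\theta_1}\frac{\alpha_+}{t_0}s^{-1-i\kappa}e^{-i\xi(s-1)},\qquad \xi=t_0(k_*^2-k^2).
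\]
Here $\mathcal K$ has zero diagonal and $\theta_1$ is a constant. The matrix $\cE$ contains terms of the previous kinds, and the error in \eqref{zeta}. That error is $O(\delta^{1/2})$ in $L^1$ and is bounded in $L^2(\jb t^{1+\gamma}dt)$. Using Lemma \ref{alg} with $\gamma_1$ in place of $\gamma$, we get, for $t\leq t'$,
\begin{equation}\label{tails}
\int_0^T\|\cE\|_\infty\lesssim\delta^{1/2},\qquad
\int_t^{t'}\|\cE\|_\infty+\Big\|\int_t^{t'}\cE\Big\|_{H^{1/2+\gamma_1}(\Omega')}\lesssim\jb t^{-\gamma_1}.
\end{equation}

Let $U_t=\mathcal KU$ with $U(0)=I$. Up to conjugation by $\mathrm{diag}(e^{i(\theta_1+\xi)},1)$, this is the fundamental matrix of \eqref{model}. Its columns are $\wt p$ and $p$, and $|p_2|^2+\sigma|p_1|^2=1$. So $U^{\pm1}$ are bounded by (H4). We claim that
\begin{equation}\label{U}
|U(t')-U(t)|\lesssim(|\xi|s)^{-1}\quad(t'\geq t),\qquad |\partial_kU|\lesssim\Delta(k)^{-1}.
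\end{equation}
The first bound follows by integrating $e^{\pm i\xi s}$ by parts. For the second, use $|\xi|s$ as the variable in \eqref{model}. Then $|\xi|$ enters only through the two endpoints and through conjugation by $\mathrm{diag}(|\xi|^{i\kappa},1)$. So the $\xi$-derivative is $O(|\xi|^{-1})$. The factor $e^{i\xi}$ affects only the off-diagonal entries, which are $O(|\xi|^{-1})$ by the first bound.

Write $n=U\tilde n$, so that $\tilde n_t=U^{-1}\cE U\tilde n$. By \eqref{tails}, $\tilde n=(0,1)+O(\delta^{1/2})$. Hence
\begin{equation}\label{amod}
a(t,k)=p_2(s,\xi)+O(\delta^{1/2}).
\end{equation}
Part (iv) on $\Omega'$ follows from \eqref{tails} and \eqref{U}. Since $|U_t|\lesssim\ell$, integration by parts gives
\[
\Big|\mathsf D\int_0^tU^{-1}\cE U\Big|\lesssim\sup_{[0,t]}|\mathsf DU|+\Big|\mathsf D\int_0^t\cE\Big|+\int_0^t\ell(t')\Big|\mathsf D\int_{t'}^t\cE\Big|\,dt' .
\]
Now apply Lemma \ref{gron}, with \eqref{tails}, \eqref{U} and $\int\ell\jb t^{-\gamma_1}\lesssim1$. On every interval $J\subset\Omega'$ we find
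\begin{equation}\label{oscJ}
\sup_{k,k'\in J}|\mathsf D(b,a)|\lesssim\int_J\frac{dk}{\Delta(k)}+|J|^{\gamma_1}c_J,\qquad \sum_Jc_J^2\lesssim1\ \text{ for disjoint intervals.}
\end{equation}
We used that the oscillation of a function on $J$ is at most $C|J|^{\gamma_1}$ times its $H^{1/2+\gamma_1}(J)$ seminorm. By H\"older's inequality, \eqref{oscJ} gives (ii) and (iii) on $\Omega'$.

\subsection{Conclusion}
By \eqref{nbound}, \eqref{amod} and (H4), $|a|\approx1$ on the real axis. The function $a$ tends to $1$ at infinity, depends continuously on $t$ in the uniform norm, and has no zeros at $t=0$. By the argument principle it never has zeros. The maximum principle gives (i).

Now \eqref{trace} gives $\|\jb kb\|_2\lesssim\delta$, so $|\tau|^{1/4}R$ is bounded in $L^2(d\tau)$. We also know that $R$ is bounded in $\A$ on $\Omega$. By interpolation, its $H^{1/2+\gamma_1}(d\tau)$ norm on $\Omega\cap\{\jb\tau\approx2^j\}$ is $O(2^{-2\gamma_1j})$. Its $\mathsf p$-variation there is therefore $O(2^{-\gamma_1j})$, and its $C^{\gamma_1}$ norm in $k$ is bounded. This proves (ii) and (iii) on $\Omega$. \qed

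\section{Pointwise estimate}\label{secpt}

Fix $t\in[1,T]$ and $x\in\R$, and put
\[
k_0=-\frac x{2t},\qquad h_0=\max(4\|w(t)\|_\infty,t^{-1/2}).
\]
Note that $|e^{i\Theta}|=\exp(-2t\Im k\,(\Re k-k_0))$.

\subsection{Bounds on the Jost solutions}

\begin{lem}\label{jost}
There is $\vartheta\in(\frac12,1)$, depending only on the constants in Proposition \ref{reg}(i), such that for $\Im k\geq0$
\begin{align}
|m^\pm(k)|^2&\lesssim1+(h_0/\Im k)^\vartheta,\label{j1}\\
|m^\pm(k)|^2&\lesssim1+(h_0/|k-k_0|)^\vartheta+(h_0/|k+k_*|)^\vartheta.\label{j2}
\end{align}
\end{lem}

\begin{proof}
If $\sigma=1$, then $|m^+|$ increases and $|m^-|$ decreases with $x$. So $|m^\pm|\leq1$.

Let $\sigma=-1$. The same computation gives $|m_2^+|^2-|m_1^+|^2\geq1$ and $|m_1^-|^2-|m_2^-|^2\geq1$, with equality for real $k$. By \eqref{rel}, $|m_2^+|\approx|m_1^-|$ on the real axis. By the maximum principle this holds in the half-plane. Consider
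\[
S=\frac{m_1^-m_2^+}a=\frac1{1-\varsigma},\qquad \varsigma=\frac{m_1^+m_2^-}{m_2^+m_1^-},\qquad |\varsigma|<1 .
\]
Then $|S|\approx|m^\pm|^2$ and $\Re S>\frac12$. For real $k$,
\[
2\Re S-1=(1-|\varsigma|^2)|S|^2\geq|S|^2/|m_2^+|^2\gtrsim|S| .
\]
Thus $|\arg S|$ stays away from $\pi/2$ on the axis, and therefore in the half-plane. Choose $\vartheta<1$ so that the same is true of $S^{1/\vartheta}$. By \eqref{ric}, $|S|\lesssim1$ for $\Im k\geq h_0$. Harnack's inequality for $\Re S^{1/\vartheta}$ now gives \eqref{j1}. Since $|S|\approx\Re S$, we also learn that Poisson averages of $|m^\pm|^2$ at a scale $h\leq h_0$ are $O((h_0/h)^\vartheta)$.

For real $k$ let $D(k)=\min(h_0,|k-k_0|,|k+k_*|)$ and $h=cD(k)$, with $c$ small. Suppose $k>k_0$. Integrate the first relation in \eqref{rel} against
\[
\mathfrak k(k')=\frac1{k'-k+i0}-\frac1{k'-k+ih}.
\]
The function $m^-/a$ is analytic above the axis and $\wt m^+$ is analytic below it. Therefore
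\[
|m^+(k)|\lesssim|m^+(k+ih)|+\Big|\int\mathfrak k\,\frac{\bar b}a\,e^{i\Theta}m^+\,dk'\Big| .
\]
The region $|k'-k|>h$ is controlled by a Poisson average. On $|k'-k|<h$, replace $\bar b/a$ by its value at $k$. By Proposition \ref{reg}(ii), the error is at most $Cc^{\gamma_1}$ times the supremum of $|m^+|$ there. Move the remaining integral to the upper semicircle, where $|e^{i\Theta}|\leq1$, and use \eqref{j1}. We obtain
\[
|m^+(k)|\leq C(h_0/h)^{\vartheta/2}+Cc^{\gamma_1}\sup_{|k'-k|<h}|m^+(k')| .
\]
For $k<k_0$ the second relation gives the same inequality, because $|m^-|\approx|m^+|$. Multiply by $D(k)^{\vartheta/2}$ and take the supremum, which is finite. For small $c$ the last term is absorbed. This proves \eqref{j2} on the axis. It extends to the half-plane because $|m^\pm|^2$ lies below its Poisson integral.
\end{proof}

\subsection{Comparison with the parabolic cylinder model}
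Let
\[
d(k)=\exp\Big(\frac1{\pi i}\int_{-\infty}^{k_0}\frac{\log|a(k')|}{k'-k}\,dk'\Big),\qquad \nu=-\frac1\pi\log|a(k_0)| .
\]
In the upper half-plane $|d|\approx1$. We have $|d|=1$ on $(k_0,\infty)$ and $|a/d|=1$ on $(-\infty,k_0)$. On these half-lines the derivatives of $d$ and $a/d$, respectively, are $O(|k-k_0|^{-1})$.

Set $n^-=m^-d/a$ and $n^+=m^+/d$. Define $\sM=(n^-,n^+)$ above the axis and $\sM=(\wt n^+,-\sigma\wt n^-)$ below it. Then $\det\sM=1$. As $k\to\pm i\infty$, we have $\sM\to I$ and $ik\sM_{12}\to w(t,x)$. The relations \eqref{rel} become
\begin{equation}\label{rel2}
\begin{array}{lll}
n^-=\wt n^++\mathcal Re^{i\Theta}n^+,&\mathcal R=\sigma(\bar b/a)d^2,&k>k_0,\\[2pt]
n^+=-\sigma\wt n^-+\mathcal Re^{-i\Theta}n^-,\quad&\mathcal R=(b/a)(a/d)^2,\quad&k<k_0 .
\end{array}
\end{equation}

Let $\mathcal R^0$ be obtained from $\mathcal R$ by freezing $a,b$ at $k_0$ and replacing $d$ by $d_0(k-k_0)^{i\nu}$, where
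\begin{equation}\label{d0}
d_0=\exp\Big(\frac1{\pi i}\int_{-\infty}^{k_0}\frac{\log|a(k')|-1_{k'>k_0-1}\log|a(k_0)|}{k'-k_0}\,dk'\Big).
\end{equation}
The problem \eqref{rel2} with $\mathcal R^0$ is the classical model problem, solved by parabolic cylinder functions. See \cite{Its,DZ2} for $\sigma=-1$ and \cite{BJM} for $\sigma=1$. We need the following facts about it. It has a solution $\sM^0$ of the same form as $\sM$, with determinant one. This solution is bounded, uniformly for $|a(k_0)|\approx1$. As $k\to\pm i\infty$, we have $\sM^0\to I$ and
\begin{equation}\label{w0}
ik\sM^0_{12}\to w^0=t^{-1/2+i\nu}e^{ix^2/4t}d_0^{-2}\,\mathcal W\big(a(k_0),b(k_0)\big),
\end{equation}
where $\mathcal W$ is a fixed smooth function with $2\sigma|\mathcal W|^2=\nu$.

\begin{prop}\label{point}
Under \eqref{boot}, $\|\eta(t)\|_\infty\lesssim\ell^{1/2}$. For some $\gamma_2>0$ and all $t\geq1$,
\[
|w-w^0|\lesssim t^{-1/2-\gamma_2}\quad\text{if }|k_0+k_*|\geq t^{-1/4},\qquad |\eta|\lesssim t^{-1/2-\gamma_2}\quad\text{if }|x|\leq2 .
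\]
\end{prop}

\begin{proof}
\emph{Step 1: An identity.} Let $\mathsf E=\sM(\sM^0)^{-1}$, with boundary values $\mathsf E_\pm$. Poisson's formula at the points $\pm iy$ gives
\[
w-w^0=-\frac1{2\pi}\lim_{y\to\infty}\int(\mathsf E_+-\mathsf E_-)_{12}\frac{y^2}{k^2+y^2}\,dk .
\]
For $k>k_0$, \eqref{rel2} says that
\[
\sM_+=(\wt n^+,n^+)\mat10{\mathcal Re^{i\Theta}}1,\qquad \sM_-=(\wt n^+,n^+)\mat1{-\sigma\overline{\mathcal R}e^{-i\Theta}}01 ,
\]
and likewise for $\sM^0$. Hence the integral over $k>k_0$ is the sum of one term of the form
\begin{equation}\label{osc}
\int_{k_0}^\infty(\mathcal R-\mathcal R^0)\frac{y^2}{k^2+y^2}\,e^{i\Theta}H\,dk
\end{equation}
and the conjugate of another. Up to sign, $H$ is the product of an entry of $n^+$ and an entry of $\sM^0$. So $H$ is analytic in the upper half-plane, and $|H|^2$ satisfies \eqref{j2}. The integral over $k<k_0$ has the same form with $e^{-i\Theta}$, and is treated symmetrically.

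\emph{Step 2: Dyadic estimate.} Put $A=(h_0\sqrt t)^{\vartheta/2}$. The region $k-k_0\leq t^{-1/2}$ contributes $O(At^{-1/2})$ to \eqref{osc}. For dyadic $L\geq1$ consider the interval $L\leq\sqrt t(k-k_0)\leq2L$. Remove from it the points within $t^{-1/2}L^{-\gamma_1}$ of $-k_*$. By \eqref{j2}, they contribute $O(At^{-1/2}L^{-\gamma_1/2})$.

At most two intervals remain. On them $|H|\lesssim AL^{\gamma_1/2}$, and the same holds on the rays $k+e^{i\pi/4}\R_+$ that start from them. Integrating along these rays, we see that $e^{i\Theta}H$ has a primitive of size $AL^{\gamma_1/2}(L\sqrt t)^{-1}$.

The remaining factor in \eqref{osc} is bounded. By Proposition \ref{reg}(iii), its $\mathsf p$-variation is at most $\mathcal N=C\log(2L)$, uniformly in $y$. We approximate it by a step function that jumps each time the factor has moved by $\epsilon$. The uniform error is $\epsilon$, and the step function has total variation at most $\mathcal N^{\mathsf p}\epsilon^{1-\mathsf p}$. Summation by parts bounds the contribution by
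\[
CAL^{\gamma_1/2}t^{-1/2}\big(L\epsilon+L^{-1}(1+\mathcal N^{\mathsf p}\epsilon^{1-\mathsf p})\big).
\]
Take $\epsilon=\mathcal NL^{-2/\mathsf p}$ and recall that $1-2/\mathsf p=-2\gamma_1$. The whole dyadic interval then contributes
\begin{equation}\label{dyad}
O(At^{-1/2}L^{-\gamma_1/2}).
\end{equation}
Summing over $L$ and taking the supremum in $x$, we get $h_0\sqrt t\lesssim(h_0\sqrt t)^{\vartheta/2}$. Thus $h_0\approx t^{-1/2}$.

\emph{Step 3: Asymptotics.} Suppose $|k_0+k_*|\geq t^{-1/4}$. By Proposition \ref{reg}(ii) and the H\"older continuity of Cauchy integrals, $|\mathcal R-\mathcal R^0|\lesssim(t^{1/4}|k-k_0|)^{\gamma_1}$. Use this where $\sqrt t|k-k_0|\leq t^{\gamma_1/16}$, and use \eqref{dyad} elsewhere. This gives the bound on $w-w^0$.

\emph{Step 4: Bounded $x$.} Let $\chi_0\in C_c^\infty$ equal $1$ on $[-2,2]$. On the time interval $[t-1,t]$, the norms of $\chi_0\eta$ in $L^2H^1$ and of $(i\partial_t+\partial_x^2)(\chi_0\eta)$ in $L^2L^2$ are $O(t^{-1/2-\gamma})$. Apply Duhamel's formula from a time at which the $H^1$ norm has this size. The dual local smoothing estimate \cite{KPV} gives $\|\chi_0\eta(t)\|_{H^{1/2}}\lesssim t^{-1/2-\gamma}$. Interpolation with \eqref{orb} gives $\|\chi_0\eta(t)\|_\infty\lesssim t^{-1/2-\gamma/2}$.

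Altogether $\|\eta\|_\infty\lesssim\min(\delta,t^{-1/2})\approx\ell^{1/2}$.
\end{proof}

\section{Closing the estimates}\label{secend}

\subsection{The higher order terms}

\begin{prop}\label{high}
Under \eqref{boot}, $\|\Kh(t)\|_{\A,t}\lesssim\delta\jb t^{-1-3\gamma}$.
\end{prop}

\begin{proof}
Let $L\geq1$ be dyadic, and let $Z(y)$ be an off-diagonal matrix supported in $y\approx L$. We first show that
\begin{equation}\label{bessel}
\Big\|\int\sT^{-1}Z\sT\,dy\Big\|_{L^2(dk)}\lesssim\jb t^{1/4}\|Z\|_2+\jb t^{-\vartheta/2}L^{\vartheta-1/2}\|Z\|_1 .
\end{equation}
By \eqref{mom}, the support can be divided into $O(\jb t^{1/2})$ intervals $J$ with $\int_J|w|\leq1$. Let $y_J$ be an endpoint of $J$. On $J$ write
\[
\sT(y)=\mathrm{diag}(e^{-ik(y-y_J)},1)\,\mathsf S(y)\,\sT(y_J).
\]
For real $k$ we have $|\mathsf S^{\pm1}|\lesssim1$ and $|\partial_y\mathsf S|\lesssim|w|$. Leave out the outer factors $\sT(y_J)^{\pm1}$ for the moment. The integral over $J$ is then $O(\|Z\|_{L^1(J)})$ in $L^\infty$. It is also $O(\|Z\|_{L^2(J)})$ in $L^2$: integrate by parts onto $\mathsf S^{\pm1}$, and use the inequalities of Minkowski and Plancherel.

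The outer factors cost $|\sT(y_J)|^2\approx|m^-(y_J)|^2$, which is bounded if $t\leq1$. If $t\geq1$, we use \eqref{j2} with $h_0\approx t^{-1/2}$. In addition, $m^-(y_J,\cdot)$ is entire of exponential type $O(L)$. So \eqref{j1} on the line $\Im k=1/L$ gives $|m^-|^2\lesssim1+(h_0L)^\vartheta$ on the real axis. Thus $|m^-|^2$ is at most a constant plus a function of $L^2$ norm $O(h_0^\vartheta L^{\vartheta-1/2})$. Summing over $J$ proves \eqref{bessel}.

Use a smooth dyadic partition in $y$ to write $\mathfrak f=\sum\mathfrak f_L$ and $\Kh=\sum K_L$. Since $[\sQ,\mathsf A]=ik[\mathsf e,\sQ]$, integrating $\partial_y(\sT^{-1}\mathfrak f_L\sQ\sT)$ gives
\[
kK_L=-\int\sT^{-1}\partial_y(\mathfrak f_L\sQ)\sT\,dy .
\]
Let $c_L=\min(1,\jb t/L)$. By \eqref{orb} and \eqref{mom}, $\|w\|_{L^2(y\approx L)}\lesssim\delta c_L$ and $\|w\|_{H^1}\lesssim\delta$. Also $\|w\|_\infty\lesssim\jb t^{-1/2}$. Hence \eqref{bessel} yields
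\[
c_L^{-1}\|K_L\|_2+\|kK_L\|_2\lesssim\delta\jb t^{-7/4}+\delta^2\jb t^{-3/2-\vartheta/2}L^{\vartheta-1/2}c_L\lesssim\delta\jb t^{-2+\vartheta/2}.
\]
As $K_L$ has exponential type $O(L)$, Bernstein's inequality and Lemma \ref{alg}(i) give
\[
\|\Kh\|_{\A,t}\lesssim\delta\jb t^{-2+\vartheta/2}\sum_L\big(L^{1/2+2\gamma}c_L+\jb t^{1/2+\gamma}c_L^{1/2}\big)\lesssim\delta\jb t^{-3/2+\vartheta/2+2\gamma}.
\]
The last exponent equals $-1-3\gamma$.
\end{proof}

\subsection{Local decay of the long range term}
The non-localized nonlinearity, including its cubic part, has a small effect near the origin.

\begin{prop}\label{long}
Under \eqref{boot}, $\|\cG[f(|\eta|^2)\eta]\|_{\Y_-}\lesssim\delta^{9/10}$.
\end{prop}

\begin{proof}
Up to a compactly supported term of size $\ell^{3/2}$, the source is the sum of $f(|w|^2)w$ and its analogue on the left. By \eqref{rep}, we must estimate $\int\psi\mathcal J\,dk$, where
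\[
\mathcal J=i\int_0^te^{-ik^2(t-t')}\big(f(|w|^2)w\big)^{\wedge}(t',k)\,dt' .
\]
Let $\varphi$ be a smooth cutoff supported in $\Omega'$, equal to $1$ for $|k+k_*|\leq k_*/4$. Let $\rho=\rho(t,0,k)$. By \eqref{weq},
\[
\mathcal J=\mathcal C-\mathcal D,\qquad \mathcal C=\what w+\rho,\qquad \mathcal D=\rho+\mathcal F,\qquad \mathcal F=e^{-ik^2t}\what w(0)-i\int_0^te^{-ik^2(t-t')}\what F\,dt' .
\]
We treat $\varphi\mathcal J$, $(1-\varphi)\mathcal C$ and $(1-\varphi)\mathcal D$ in turn.

\emph{The term $\varphi\mathcal J$.} For $y\geq0$ and $k\in\Omega'$, the phase $ky-k^2(t-t')$ has $k$-derivative $\gtrsim y+t-t'$. Repeated integration by parts bounds the contribution, in $\|\cdot\|_-$, by $C\int_0^t\jb{t-t'}^{-2}\|w(t')\|_\infty^3dt'$. Its $\Y$ norm is $O(\delta^{9/10})$.

\emph{The term $(1-\varphi)\mathcal C$.} By Proposition \ref{reg}(i), $\rho$ is analytic and $O(1)$ in the upper half-plane. For $\Im k\geq4\|w\|_\infty$, \eqref{ric} gives
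\[
\mathcal C=-\sigma\int_0^\infty e^{iky}\bar w(y)\rho(y,k)^2\,dy .
\]
Using also $|\what w|\leq\|w\|_\infty/\Im k$, we get $|\mathcal C|\lesssim(\|w\|_\infty/\Im k)^3$ for all $\Im k>0$. Extend $\varphi$ to $0\leq\Im k\leq\beta/2$, with compact support and $\bar\partial\varphi=O((\Im k)^3)$. Stokes' formula gives $\int\varphi\psi\mathcal C\,dk=O_-(\ell^{3/2})$.

In $\int\psi\mathcal C\,dk$ we move the contour to $\Im k=\beta$. In the integral form of \eqref{ric}, integrate the linear term by parts and absorb the cubic term. On this line we find
\[
|\rho(y,k)|\lesssim\jb k^{-1}\int_y^\infty e^{-3\beta(y'-y)/4}(|w|+|w_x|)\,dy' .
\]
Young's inequality then gives $|\mathcal C|\lesssim\jb k^{-2}\|w\|_\infty\|w\|_{H^1}\|w\|_-$. By \eqref{psib} and Plancherel's theorem, the integral is $O_-(\delta\ell^{1/2}(\ell+e))$. Both contributions are $O(\delta^{9/10})$ in $\Y_-$.

\emph{The term $(1-\varphi)\mathcal D$.} We use the notation of Section \ref{secaway}, and put $q=n_1/n_2$. By \eqref{nbound}, $\|q\|_\A\lesssim\delta^{3/4}$. From $m=(I+X)\breve n$ we get
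\[
\mathcal D=e^{-ik^2t}\Phi-\sigma\bar Pe^{-2ik^2t}q^2+O(|P|^2),\qquad \Phi=q+e^{ik^2t}(\mathcal F-P).
\]
The last term contributes $O_-(\ell^2)$. For the middle term, fix the amplitude and argue as in Lemma \ref{alg}(iv). Since $P$ decays rapidly in $k$, the Fourier transform in $\tau$ and its derivative both lie in the weighted $L^2$ space. This gives the pointwise bound $O_-(\ell\jb t^{-1/2-\gamma}\|q\|_\A^2)$. Its $\Y$ norm is $O(\delta^{5/2})$.

Finally, $(\partial_t+ik^2)(\mathcal F-P)=-ir$. So the linear forcing in \eqref{E} cancels:
\[
\Phi_t=\Phi_1+e^{-ik^2t}\Phi_2,\qquad \Phi_1=e^{ik^2t}(\Kh+E')_{12}+(E_{11}-E_{22})q,\qquad \Phi_2=-E_{21}q^2 .
\]
By \eqref{e2}, \eqref{nbound} and Proposition \ref{high},
\[
\|\Phi(0)\|_\A+\int_0^T\big(\|\Phi_1\|_\A+\|\Phi_2\|_\A\big)\,dt\lesssim\delta^{9/10}.
\]
In $e^{-ik^2t}\Phi(t)$, the term $\Phi_1(t')$ carries the phase $e^{-ik^2t}$, and $\Phi_2(t')$ carries $e^{-ik^2(t+t')}$. Since $\jb t\leq\jb{t+t'}$, Lemma \ref{alg}(iv) applies to both. Minkowski's inequality in $t'$ finishes the proof.
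\end{proof}

\begin{prop}\label{close}
Under \eqref{boot}, $\|g\|_{\Y_-}\lesssim\delta^{9/10}$.
\end{prop}

\begin{proof}
By \eqref{etaeq},
\[
\eta=e^{-itH_0}\eta(0)+\cG[F^\eta-V_0\eta]-\cG[f(|\eta|^2)\eta].
\]
Let $\mathcal U=\cV_{\omega_0}-V_0$ and $p=e^{-i\omega_0t}\cG[e^{i\omega_0t}\mathcal Ug]$. Insert \eqref{frozen}, and use Lemma \ref{lin}(i), (iii), (iv) and Proposition \ref{long}. We get $\|g-p\|_{\Y_-}\lesssim\delta^{9/10}$.

On the other hand, $ip_t=\cL_{\omega_0}p+\mathcal U(g-p)$ and $p(0)=0$. By Lemma \ref{lin}(ii), $\Pi_{\omega_0}p$ is $O(\delta^{9/10})$ in $\Y_-$, and hence so is $\Pi_{\omega_0}g$. Since $g=\Pi_\omega g$, we have $\|g-\Pi_{\omega_0}g\|_-\lesssim\delta\|g\|_-$. The claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Repeat the proof of Proposition \ref{high} with the crude bound $|\sT|\leq\exp\|w\|_1$. It shows that $\|\Kh\|_{\A,t}$ is locally bounded in time, without any assumption. Thus \eqref{boot} holds for small $T$, and the quantities in it are continuous in $T$. For small $\delta$, Propositions \ref{modes}, \ref{high} and \ref{close} improve all three bounds. Hence \eqref{boot} holds for all $T$, and the preceding arguments apply with $T=\infty$.

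Propositions \ref{modes} and \ref{point} now give \eqref{decay} and \eqref{damp}. By Proposition \ref{reg}(iv), $(b,a)$ converges as $t\to\infty$, locally uniformly off $-k_*$. Let $W_+(-k_0)$ be the value of $d_0^{-2}\mathcal W$ computed from the limit.

If $|k_0+k_*|\geq t^{-1/4}$, then $\nu$ and $\mathcal W$ differ from their limits by $O(t^{-\gamma_1})$. The factor $d_0$ also converges at a power rate. To see this, split \eqref{d0} according to $|k'-k_0|$. Use Proposition \ref{reg}(ii) below $t^{-1/2}$, parts (i) and (iv) between $t^{-1/2}$ and $t$, and \eqref{trace} beyond $t$. So \eqref{w0} and Proposition \ref{point} give \eqref{asym} for $w$, with profile $W_+$ and the stated pointwise error.

Since $w=0$ for $x<0$, the function $W_+$ vanishes on the negative half-line. Adding the corresponding formula on the left gives \eqref{asym} for $\eta$, because $\eta$ is negligible for $|x|\leq2$. By \eqref{trace} and dominated convergence, $\|w(t)\|_2^2\to2\|W_+\|_2^2$; the second trace identity controls large $k$. Thus the rescaled profiles converge almost everywhere and their $L^2$ norms converge. Hence they converge in $L^2$.

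Formula \eqref{prof} follows from \eqref{amod} and $2|W_+|^2=|\nu|$. Integration by parts in \eqref{model} gives $|p_1(\infty,\xi)|=\alpha/|\xi|+O(\xi^{-2})$ for large $\xi$. One of $\alpha_\pm$ is positive by (H3), so $\|W\|_\infty\gtrsim1$. \qed

\appendix
\section{Verification of the hypotheses}\label{app}

\subsection{Proof of \eqref{crit}}
Multiplying $p_1$ by $s^{i\kappa}e^{i\xi s}$ turns \eqref{model} into
\[
p'=\big(i\xi\mathsf e+s^{-1}\mathsf N\big)p,\qquad \mathsf N=\mat{i\kappa}\alpha{-\sigma\alpha}0 .
\]

Let $\sigma=-1$, so that $|p_2|\geq1$. The eigenvalues of $\mathsf N$ are $i\kappa/2\pm(\alpha^2-\kappa^2/4)^{1/2}$. If $\alpha>0$ and $|\kappa|\leq2\alpha$, then $s^{\mathsf N}$ is unbounded, and so is $p_2(s,0)$. If $|\kappa|>2\alpha$, then $s^{\pm\mathsf N}$ are bounded, and Gronwall's inequality bounds $p$ for $|\xi|s\leq C$. For $|\xi|s\geq C$, one integration by parts in \eqref{model} leaves boundary terms $O(1/C)$ and a coefficient $O(|\xi|^{-1}s^{-2})$. So $p$ stays bounded, locally uniformly in $(\alpha,\kappa)$.

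Let $\sigma=1$, and put $\mathfrak r=\min(|\kappa|,|\kappa|^{1/2})$. The flow is unitary. On the interval where $|\xi s+\kappa|\leq\mathfrak r/2$, we have $\int\alpha\,ds/s\lesssim\alpha\mathfrak r/|\kappa|\leq c_0$. Outside it there are at most two intervals. On each of them the orthonormal eigenvectors of the coefficient matrix turn monotonically, and stay within an angle $O(\alpha/\mathfrak r)$ of the coordinate axes. The moduli of the components of $p$ in this basis change by at most a constant times the total angle. Hence $|p_1|\lesssim c_0$ for all $s$, and $|p_2|\geq\frac12$ if $c_0$ is small.

\subsection{Proof of Corollary \ref{cor}}
Let $\varepsilon=\|Q\|_2$ and $a_{jl}=\int\varphi_j^2\varphi_l^2$. Bifurcation from $E_0$ and perturbation of a simple eigenvalue give
\begin{gather*}
Q=\varepsilon\varphi_0+O(\varepsilon^3),\qquad \phi_+=\varphi_1+O(\varepsilon^2),\qquad \phi_-=O(\varepsilon^2),\\
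\omega=-E_0+2\sigma a_{00}\varepsilon^2+O(\varepsilon^4),\qquad \lambda=E_1+\omega-4\sigma a_{01}\varepsilon^2+O(\varepsilon^4).
\end{gather*}
The quantities $Q/\varepsilon$, $\phi_\pm$, $\omega$ and $\lambda$ are smooth in $\varepsilon^2$. Hypotheses (H1) and (H2) follow by perturbation from $\varepsilon=0$. Indeed the weighted resolvent of $-\partial_x^2+V$ is bounded away from $E_0$ and $E_1$, up to the continuous spectrum. Next, $G_1=2\sigma\varepsilon\varphi_0\varphi_1^2+O(\varepsilon^3)$ modulo $\varphi_0,\varphi_1$. Hence $|y_+|+|y_-|\approx\varepsilon$, which gives (H3).

To compute $\Lambda$, note that $N_2$ and $Y$ are $O(\varepsilon)$. Pairing \eqref{veq} with $\partial_\omega Q$ shows that the quadratic part of $\mu$ is
\[
\mu_2(z)=2\sigma a_{01}(2|z|^2+\Re z^2)+O(\varepsilon|z|^2).
\]
The pairings with $iQ$, $\Xi1$ and $\Xi i$ show that the quadratic parts of $\omega'$ and $z'$ are $O(\varepsilon)$. They also show that the cubic part of $iz'$ is $\mu_2(z)z-2\sigma a_{11}|z|^2z+O(\varepsilon|z|^3)$. Therefore, up to $O(\varepsilon)$,
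\[
\mu_1=4\sigma a_{01},\quad \lambda_1=\sigma(4a_{01}-2a_{11}),\quad \mathfrak n=\tfrac12,\quad \frac{\partial_\omega(k_\omega^2)}{\mathfrak m'}=\sigma(2a_{00}-8a_{01}).
\]
By \eqref{Lam}, $\Lambda=-\sigma c(V)+O(\varepsilon)$. Thus $|\kappa|\approx\varepsilon^{-2}$ and $\alpha_\pm\lesssim\varepsilon^{-1}$. Also $\alpha_\pm^2/|\kappa|\leq k_\omega/|\Lambda|$. Now \eqref{crit} gives (H4) in both cases.

\emph{An example for $\sigma=-1$.} Take $V=-n(n+1)\operatorname{sech}^2x$ with $n$ slightly less than $2$. Its eigenvalues are $-n^2$ and $-(n-1)^2$, and it has no zero resonance. By continuity, we may check the other conditions at $n=2$. There $k^2=2$, $\varphi_0\propto\operatorname{sech}^2x$ and $\varphi_1\propto\operatorname{sech}x\tanh x$. One finds $(a_{00},a_{01},a_{11})=(18,6,9)/35$, so $c(V)=6/35$. Let
\[
\psi=k\tanh x\sin kx-\operatorname{sech}^2x\cos kx,\qquad J_l=\int\operatorname{sech}^lx\cos kx\,dx>0 .
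\]
From $l(l+1)J_{l+2}=(l^2+2)J_l$ we get $\int(\operatorname{sech}^4x-\operatorname{sech}^6x)\psi\,dx=\frac4{35}J_4\neq0$.

\emph{An example for $\sigma=1$.} Take a square well of depth $B\in[6,8]$ on $|x|<\pi/2$, and add Dirac masses of strength $L$ at $\pm\pi/2$. For large $L$, the matching conditions give exactly two eigenvalues and no zero resonance. As $L\to\infty$, the eigenvalues tend to $1-B$ and $4-B$. The eigenfunctions tend to multiples of $\cos x$ and $\sin2x$ in the well, and are $O(L^{-1}e^{-|x|})$ outside. Hence $c(V)\to-1/(2\pi)$.

The even solution $\psi$ with $\psi(0)=1$ is $O(L\jb x)$ outside the well. So $\int\varphi_0\varphi_1^2\psi$ tends to a nonzero multiple of
\[
\int_{-\pi/2}^{\pi/2}\cos x\,\sin^22x\,\cos(\sqrt7x)\,dx=\tfrac49\cos(\sqrt7\pi/2)\neq0 .
\]
Fix a large $L$, and choose $B$ near $7$ so that $k$ is positive and small. The conditions of the corollary are strict, and they persist when the potential is mollified. \qed

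\end{document}
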